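# Zero sets and the width–volume inequality in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M^n,g)$ be a closed manifold conformal to one of nonnegative Ricci curvature, and let $1\le k\le n-1$. We prove that $M$ admits a map to $\mathbb R^{n-k}$ all of whose fibres have $k$-volume at most $C(n)\operatorname{Vol}(M)^{k/n}$. We also prove that its $p$-widths by $k$-cycles are at most $C(n)\operatorname{Vol}(M)^{k/n}p^{(n-k)/n}$ for every $p$. Both bounds have versions for every conformal class, and they extend to integral cycles. In this generality they were known only for hypersurfaces.

## 1. Introduction

Throughout, $(M,g)$ is a closed connected smooth Riemannian $n$-manifold of volume $V$, and
$$1\le k\le n-1,\qquad c=n-k .$$
Let $G=\mathbb Z_2$, or let $G=\mathbb Z$ and $M$ be oriented. Let $\mathcal Z_k(M;G)$ be the zero component of the space of flat $k$-cycles of finite mass, with the flat topology. Almgren's isomorphism [Al62, GL] identifies $\pi_c(\mathcal Z_k(M;G))$ with $H_n(M;G)=G$.

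The fundamental class $\lambda\in H^c(\mathcal Z_k(M;G);G)$ is pulled back from $\mathcal Z_k(S^n;G)\simeq K(G,c)$ by a degree one map $M\to S^n$. We use only that $\lambda$ restricts to Almgren's isomorphism on $\pi_c$.

A *$p$-sweepout* is a continuous map $F$ from a finite complex to $\mathcal Z_k(M;G)$ that satisfies $F^*\lambda^p\ne0$ and has no concentration of mass:
$$\lim_{r\to0}\ \sup_{x,y}\|F(x)\|(B(y,r))=0 .$$
The *$p$-width* $\omega_p^k(M,g;G)$ is the infimum of $\sup_x\mathbf M(F(x))$ over all $p$-sweepouts.

Gromov proposed these numbers as nonlinear analogues of Laplace eigenvalues. Korevaar [Ko] and Hassannezhad [Ha] bounded eigenvalues in terms of the volume and the conformal class. The relevant invariant is
$$\operatorname{MCV}(M,g)=\inf\{\operatorname{Vol}(M,g_0): g_0\text{ conformal to }g,\ \operatorname{Ric}_{g_0}\ge-(n-1)\}.$$
It vanishes if the conformal class contains a metric with $\operatorname{Ric}\ge0$. The problem we settle is whether the widths obey the analogous bound for every $k$.

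### Previous results

* **Hypersurfaces.** Glynn-Adey and Liokumovich [GAL] proved $\omega_1^{n-1}\le C(n)V^{(n-1)/n}(1+\operatorname{MCV})^{1/n}$, and treated all $p$ when $\operatorname{Ric}\ge0$. Sabourau [Sa] independently treated $p=1$ with $\operatorname{Ric}\ge0$. Wang [Wa] proved $\omega_p^{n-1}\le C(n)V^{(n-1)/n}(p+\operatorname{MCV})^{1/n}$ for all $p$.
* **Higher codimension, $p=1$.** Guth [Gu07] proved the width–volume inequality for open subsets of $\mathbb R^n$. For curved manifolds, the only case I know of is that of Liokumovich and Zhou [LZ], with $n=3$, $k=1$ and $\operatorname{Ric}>0$. See [NRS] for a survey, and for curvature-free bounds on weaker one-dimensional invariants.
* **A fixed manifold, $p\to\infty$.** Gromov [Gr] and Guth [Gu09] found the growth rate $p^{c/n}$ for mod 2 cycles. The Weyl law $\omega_p^k\sim a(n,k)V^{k/n}p^{c/n}$ for mod 2 cycles was proved in special cases in [LMN, GL, St], and recently for all $k$ by Wu [Wu]. It gives no uniform bound for a given $p$.
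* **Integral cycles.** Guth's upper bound relies on cancellation mod 2. For what is known about integral cycles in Euclidean space through algebraic families, see [Gu09, Example 5 and Appendix 2] and [AHK].

### New results

The main result is a Bézout-type inequality.

**Theorem A.** For every $m\ge c$ there is a Lipschitz map $\Psi:M\to\mathbb R^m$, polynomial on each simplex of a smooth triangulation, such that for **every** affine subspace $\Pi\subset\mathbb R^m$ of codimension $c$,
$$\mathcal H^k_g\big(\Psi^{-1}(\Pi)\big)\le C(n)\,V^{k/n}\,\big(m+\operatorname{MCV}(M,g)\big)^{(n-k)/n}.$$

**Theorem B.** For every $p\ge1$,
$$\omega_p^k(M,g;G)\le C(n)\,V^{k/n}\,\big(p+\operatorname{MCV}(M,g)\big)^{(n-k)/n}.$$
If $G=\mathbb Z$ and $c=1$ we assume $p=1$, since then $\lambda^2=0$. The integral sweepouts we construct also detect $\lambda^p$ mod 2, and they detect it rationally when $c$ is even.

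**Corollary C.**

1. If $\operatorname{Ric}_g\ge-(n-1)\kappa^2$ with $\kappa\ge0$, there is a Lipschitz map $M\to\mathbb R^{n-k}$ all of whose fibres have $k$-volume at most $C(n)(V^{k/n}+\kappa^{n-k}V)$.
2. Let $\Omega\subset\mathbb R^n$ be a bounded smooth domain and $k\le n-2$. The $p$-widths of $\Omega$ by relative integral $k$-cycles are at most $C(n)\operatorname{Vol}(\Omega)^{k/n}p^{(n-k)/n}$.

By the Weyl law, Theorem B with $G=\mathbb Z_2$ is sharp up to the constant $C(n)$ on every manifold, for all large $p$. The term $\operatorname{MCV}$ cannot be dropped, already for surfaces [GAL].

### Method and credit

We follow the idea of Beck, Becker-Kahn and Hanin [BBH]. Suppose that no member of a finite-dimensional space of functions is too degenerate, so that its zero sets are locally those of polynomials. Then these zero sets form a sweepout without concentration of mass, and bounding widths reduces to bounding nodal volumes. They apply this in codimension one, to eigenfunctions of an auxiliary analytic metric.

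We apply it to the common zeros of $c$ functions. Eigenfunctions of $g$ are not suitable: according to [OAI], the required nodal bound fails even for smooth metrics near the round $S^3$. So we build the functions by hand, as a sum $\Xi_0+\Xi_1+\cdots$ of rapidly decreasing terms on finer and finer scales.

A dimension count shows that, at each scale, a given system of $c$ equations degenerates in only $O(m)$ cells. This replaces the bound on vanishing order in [BBH]. Similar counts of exceptional cells occur in [Gu09] and [Wu]. Outside these cells, the zero set lies along the last term of a filtration by minimal separating sets.

Such separating sets come from Papasoglu's work on Uryson width [Pa]; see also Alpert's filtrations [Alp]. They require no filling inequality, and this is why a Ricci bound suffices. The use of annuli and of Hölder's inequality for the conformal factor follows [Ko, GNY, GAL].

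## 2. Conventions and quoted results

Write $g=\varphi^2g_0$, where $\operatorname{Ric}_{g_0}\ge-(n-1)$ and $V_0:=\operatorname{Vol}(M,g_0)\le\operatorname{MCV}(M,g)+1$. Let $\mu$ and $\mu_0$ be the volume measures of $g$ and $g_0$.

Distances $d$ and balls in $M$ refer to $g_0$. The closed $h$-neighbourhood of $Y$ is $Y^{+h}$. An *annulus* and its dilates are
$$A=A(x;a,b)=\{y:a\le d(x,y)<b\},\qquad tA=A(x;a/t,tb),$$
where $0\le a<b$ and $t\ge1$. Balls are annuli with $a=0$.

Constants $C$ depend only on $n$. Constants $C'$ may also depend on $M,g,g_0,m$, but not on the mesh $\delta$ introduced below.

We use the following known results.

**(T1) Bishop–Gromov.** For $r\le10$ we have $\mu_0(B(x,r))\le Cr^n$ and $\mu_0(B(x,2r))\le C\mu_0(B(x,r))$. The usual packing and covering bounds follow.

**(T2) Triangulations** [Bo, BDG]. For all small $\delta$, $(M,g_0)$ has a smooth triangulation $K$ whose $n$-simplices have diameter at most $\delta$ and are $C$-bi-Lipschitz parametrized by the regular simplex of side $\delta$. The constant depends only on $n$ because, for small $\delta$, the metric $\delta^{-2}g_0$ has $|\sec|\le1$ and injectivity radius at least $1$.

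**(T3) Annuli** [GNY, Theorem 1.1]. Let $X$ be a compact metric space in which every ball is covered by $N$ balls of half the radius. Let $\nu$ be a finite nonatomic Borel measure on $X$. For each integer $s\ge1$ there are annuli $A_1,\dots,A_s$ in $X$ with $\nu(A_l)\ge\nu(X)/(C(N)s)$ and with the $2A_l$ pairwise disjoint.

**(T4) Semialgebraic sets.** We use their dimension theory [BCR] and the following bound [YC, Chapter 5]. If $Z\subset\mathbb R^N$ is semialgebraic of dimension at most $j$, then $\mathcal H^j(Z\cap B_r)\le\Gamma r^j$ for every ball $B_r$. Here $\Gamma$ depends only on $N$ and on the number and degrees of the defining polynomials.

We also use the compactness theorem for flat chains and the lower semicontinuity of mass [Fe, §4.2].

### Weights

Fix $m\ge c$, and take $K$ as in (T2), with vertex set $K_0$. By (T1), each vertex lies in at most $C$ simplices. Take $\delta$ so small that $\varphi^n$ varies by at most a factor $2$ on each simplex. Put
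$$w(v)=(\delta\varphi(v))^k\quad(v\in K_0),\qquad w(Y)=\sum_{v\in Y\cap K_0}w(v)\quad(Y\subset M).$$
For $Y\subset K_0$, let $N(Y)$ consist of $Y$ and all vertices adjacent to it. There is $D=D(n)\ge1$ with
$$w(N(Y))\le D\,w(Y).\tag{1}$$
For an $n$-simplex $\sigma\ni v$ we have $\delta^cw(v)\le C\int_\sigma\varphi^k\,d\mu_0$. Summing and applying Hölder's inequality gives, for all $Y\subset M$,
$$\delta^c\,w(Y)\le C\,\mu(Y^{+\delta})^{k/n}\,\mu_0(Y^{+\delta})^{c/n}.\tag{2}$$

For a partition $\mathcal P$ of $K_0$, let $W(\mathcal P)$ be the vector space of maps $M\to\mathbb R^m$ that are affine on each simplex and constant on each class of $\mathcal P$. The *rank* of an affine map means the rank of its linear part.

## 3. A sequence of partitions

This section contains all the Riemannian geometry in the proof.

**Proposition 1.** For all small $\delta$ there are an integer $I\ge0$, partitions $\mathcal P_0,\dots,\mathcal P_I$ of $K_0$, and sets $S^0,\dots,S^I\subset K_0$ with the following properties.

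* **(P1)** If $\Xi_l\in W(\mathcal P_l)$ for $l\le i$, and an $n$-simplex $\sigma$ has no vertex in $S^i$, then $(\Xi_0+\dots+\Xi_i)|_\sigma$ has rank less than $c$.
* **(P2)** $w(S^0)\le CV^{k/n}(m+V_0)^{c/n}$.
* **(P3)** If $1\le i\le I$ and $Y\in\mathcal P_{i-1}$, then $w(S^i\cap Y^{+\delta})\le C\,2^{-i}(i+1)^c\,(V/m)^{k/n}$.
* **(P4)** Each class of $\mathcal P_I$ meets at most $C'\delta^{-1/2}$ of the $n$-simplices.

### 3.1. Scales

Put
$$\theta=(2D)^{-n},\qquad \eta_i=\theta^i\,V/m,\qquad \rho=\delta^{1-1/(4n)},$$
and let $I$ be the largest integer with $\eta_I\ge\delta^{n-1/2}$. As $\delta\to0$ we have $I=O(\log(1/\delta))$ and $\rho^n=\delta^{n-1/4}$. So for small $\delta$ we have $I\ge0$ and
$$\rho\le\frac1{100},\qquad (I+1)\delta\le\frac{\rho}{100n},\qquad \mu(B(x,2\rho))\le\frac{\eta_I}2\quad\text{for all }x.\tag{3}$$

For $0\le i\le I$, an *$i$-annulus* is an annulus $A=A(x;a,b)$ with
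$$\rho\le b\le1,\qquad a=0\ \text{ or }\ a\ge\rho,\qquad \mu(2A)\le\eta_i .$$
A set is *$i$-small* if it lies in $\frac54A$ for some $i$-annulus $A$. Points are $i$-small, and an $i$-small set is $l$-small for $l\le i$. We record two consequences of (3).

**(a)** Every annulus $A(x;a,b)$ with $b\le1$ and $\mu(2A)\le\eta_i/2$ lies in an $i$-annulus. Indeed, if $a<\rho$, take the ball $B(x,\max(b,\rho))$.

**(b)** If $A$ is an $i$-annulus, then $(\frac54A)^{+2\delta}\subset\frac32A$.

### 3.2. Construction, and proof of (P1) and (P4)

The *components* of a set of vertices are those of the subgraph it induces in the 1-skeleton of $K$.

Set $S_0^i=K_0$ for all $i$, and $S_j^{-1}=\emptyset$ for $j\ge1$. For $i=0,\dots,I$ in turn, and for $j=1,\dots,c$ in turn, do the following.

* Choose $T^i_j\subset S^i_{j-1}$ **of least weight** such that all components of $S^i_{j-1}\setminus T^i_j$ are $i$-small. The whole of $S^i_{j-1}$ is a competitor, so a minimizer exists.
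* Put $S^i_j=T^i_j\cup N(S^{i-1}_j)$.

By induction on $i$, we have $K_0=S^i_0\supset S^i_1\supset\dots\supset S^i_c$.

Put $S^i=S^i_c$. Let $\mathcal P_i$ consist of the components of the sets $S^i_j\setminus S^i_{j+1}$ for $0\le j<c$, together with the singletons in $S^i_c$. Every class of $\mathcal P_i$ is $i$-small.

*Proof of (P1).* The *$l$-depth* of a vertex $v$ is the largest $j$ with $v\in S^l_j$. Let $u_l$ and $U_l$ be the least and greatest $l$-depths of the vertices of $\sigma$. Since $S^l_c\subset S^i_c$, we have $U_l<c$ for $l\le i$.

Any two vertices of $\sigma$ are adjacent. So vertices of $\sigma$ of equal $l$-depth lie in the same class of $\mathcal P_l$, and $\Xi_l|_\sigma$ has rank at most $U_l-u_l$. The inclusion $N(S^{l-1}_j)\subset S^l_j$ gives $u_l\ge U_{l-1}$ for $l\ge1$. Hence the sum has rank at most
$$\sum_{l\le i}(U_l-u_l)\le U_i<c.\qquad\square$$

*Proof of (P4).* By (b), the simplices meeting a class of $\mathcal P_I$ lie in a set of $\mu$-measure at most $\eta_I\le C\delta^{n-1/2}$. Each $n$-simplex has $\mu$-measure at least $\delta^n/C'$. $\square$

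### 3.3. Density bounds

We have $S^i_j=\bigcup_{l=0}^iN^{i-l}(T^l_j)$ for $j\ge1$. So (1) gives, for all $Y\subset M$,
$$w(S^i_j\cap Y)\le\sum_{l=0}^iD^{i-l}\,w(T^l_j\cap Y^{+I\delta}).\tag{4}$$

Minimality is used only through the following inequality: if $Y$ is $l$-small, then
$$w(T^l_j\cap Y)\le w\big(S^l_{j-1}\cap(Y^{+\delta}\setminus Y)\big).\tag{5}$$
To prove it, let
$$T'=(T^l_j\setminus Y)\cup\big(S^l_{j-1}\cap(Y^{+\delta}\setminus Y)\big).$$
Edges have length at most $\delta$, so a component of $S^l_{j-1}\setminus T'$ that meets $Y$ lies in $Y$. Any other component is a connected subset of $S^l_{j-1}\setminus T^l_j$. Thus all components are $l$-small. Hence $w(T^l_j)\le w(T')$, which gives (5).

**Lemma 2.** Let $0\le j\le c$ and $h\ge(I+1)\delta$. If $Y^{+2jh}$ is $i$-small, then
$$w(S^i_j\cap Y)\le D^i(i+1)^j\,(2\delta/h)^j\,w(Y^{+2jh}).$$

*Proof.* We induct on $j$, the case $j=0$ being trivial. Let $j\ge1$ and $l\le i$. Apply (5) to the sets $Y^{+(h+s\delta)}$ for the integers $0\le s<\lfloor h/\delta\rfloor$. The shells on the right of (5) are disjoint and lie in $Y^{+2h}$. Averaging over $s$ gives
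$$w(T^l_j\cap Y^{+h})\le(2\delta/h)\,w(S^l_{j-1}\cap Y^{+2h}).$$
By the inductive hypothesis this is at most $D^l(i+1)^{j-1}(2\delta/h)^jw(Y^{+2jh})$. Now use (4). $\square$

Define
$$\Lambda_i=D^i(i+1)^c\,\eta_i^{k/n}.$$
Since $k\ge1$, the choice of $\theta$ gives
$$\Lambda_i\le2^{-i}(i+1)^c\,(V/m)^{k/n}.\tag{6}$$

Let $\nu_i$ be the nonatomic measure obtained by spreading the weight $w(v)$ of each $v\in S^i$ uniformly over $B(v,\delta)$. For Borel sets $Y$,
$$\nu_i(Y)\le w(S^i\cap Y^{+\delta}),\qquad w(S^i\cap Y)\le\nu_i(Y^{+\delta}).$$

**Lemma 3.** Every $i$-annulus $A=A(x;a,b)$ satisfies $\nu_i(A)\le C\Lambda_i$.

*Proof.* Write $r=d(x,\cdot)$. For $t\in\{a,b\}$ put
$$h_t=\frac t{100n},\qquad E_t=\{|r-t|\le2h_t\}.$$
If $a=0$, omit everything below that concerns the inner radius. By (3), $h_t\ge(I+1)\delta$.

For integers $0\le s<\lfloor h_a/\delta\rfloor$ and $0\le s'<\lfloor h_b/\delta\rfloor$, consider
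$$Y=\{a-h_a-s\delta\le r\le b+h_b+s'\delta\}.$$
This set contains $A^{+(I+1)\delta}$ and lies in $\frac54A$. The set $Y^{+\delta}\setminus Y$ lies in two shells of width $\delta$, one in $E_a$ and one in $E_b$. The inner shells for different $s$ are disjoint, as are the outer shells for different $s'$. Averaging (5) over $s$ and $s'$ gives, for $l\le i$,
$$w\big(T^l_c\cap A^{+(I+1)\delta}\big)\le\sum_t\frac{2\delta}{h_t}\,w(S^l_{c-1}\cap E_t).$$

The $(2(c-1)h_t+\delta)$-neighbourhood of $E_t$ lies in $\{|r-t|\le t/50\}$, hence in $\frac54A\cap B(x,2t)$. By Lemma 2, (2) and (T1), each term on the right is at most
$$CD^l(i+1)^{c-1}\,t^{-c}\,\mu(2A)^{k/n}\mu_0(B(x,2t))^{c/n}\le CD^l(i+1)^{c-1}\eta_i^{k/n}.$$
Now apply (4) to $A^{+\delta}$. $\square$

**Lemma 4.** Every ball $B=B(x,R)$ with $R\le1/10$ satisfies
$$\nu_i(B)\le C\Big(1+\frac{\mu(4B)}{\eta_i}\Big)\Lambda_i .$$

*Proof.* Assume $\nu_i(B)>0$. Let $X$ be the closed ball of radius $4R$ about $x$, with the restricted metric. By (T1), we may apply (T3) to $X$ and $\nu_i|_B$ with $N=N(n)$. For any $s$ we get annuli $A_l=A(x_l;a_l,b_l)$, $1\le l\le s$, such that
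$$\nu_i(A_l\cap B)\ge\frac{\nu_i(B)}{Cs}$$
and the sets $2A_l\cap X$ are disjoint. After decreasing $b_l$ without changing $A_l\cap B$, we may assume that some $y_l\in A_l\cap B$ has $d(x_l,y_l)\ge b_l/2$.

If $b_l>R$, then $B(y_l,R/4)\subset2A_l\cap X$. By (T1), this happens for at most $C_1=C_1(n)$ indices.

If $b_l\le R$, then $2A_l\subset4B$. At most $2\mu(4B)/\eta_i$ of these indices have $\mu(2A_l)>\eta_i/2$.

Take $s=\lfloor C_1+2\mu(4B)/\eta_i\rfloor+1$. Then some $A_l$ has $b_l\le R$ and $\mu(2A_l)\le\eta_i/2$. By (a) and Lemma 3, $\nu_i(A_l)\le C\Lambda_i$. Hence $\nu_i(B)\le Cs\Lambda_i$. $\square$

### 3.4. Proof of (P2)

Cover $M$ by balls $B$ of radius $1/10$ such that the balls $8B$ have overlap at most $C$.

If $\mu(8B)>\eta_0$, Lemma 4 gives $\nu_0(B)\le C\mu(8B)\eta_0^{-c/n}$. These balls contribute at most
$$CV\eta_0^{-c/n}=CV^{k/n}m^{c/n}.$$

If $\mu(8B)\le\eta_0$, then $4B$ is a $0$-annulus. Apply Lemma 2 with $Y=B^{+\delta}$, $j=c$ and $h=1/(100n)$, and then apply (2). This gives
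$$\nu_0(B)\le C\mu(4B)^{k/n}\mu_0(4B)^{c/n}.$$
By Hölder's inequality these balls contribute at most $CV^{k/n}V_0^{c/n}$.

Since $w(S^0)=\nu_0(M)$, this proves (P2). $\square$

### 3.5. Proof of (P3)

By (b) and (6), it suffices to show that $\nu_i(\frac32A)\le C\Lambda_i$ for every $(i-1)$-annulus $A=A(x;a,b)$. Recall that $\mu(2A)\le\eta_i/\theta$ and that $\theta$ depends only on $n$.

Consider the dyadic shells $\Sigma_s=A(x;2^s,2^{s+1})$, $s\in\mathbb Z$. If $\Sigma_s\cap\frac32A$ is nonempty, it is covered by at most $C$ balls $B$ of radius $2^s/100$ centred in it. These balls have radius less than $1/10$ and satisfy $4B\subset2A$. By Lemma 4,
$$\nu_i\big(\Sigma_s\cap\tfrac32A\big)\le C\Lambda_i.\tag{7}$$

Call $\Sigma_s$ *inner* if $[2^s,2^{s+1})\subset[a,b)$. At most four shells that meet $\frac32A$ are not inner, and (7) handles them. The inner shells satisfy
$$\sum_s\mu(2\Sigma_s)\le3\mu(2A)\le3\eta_i/\theta .$$

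Starting from the outside, take a maximal block of consecutive inner shells with $\sum\mu(2\Sigma_s)\le\eta_i/2$. The block may be empty or infinite. Then take the next shell alone, and repeat. Each completed round uses more than $\eta_i/2$ of the total, so there are at most $C$ rounds.

The single shells are handled by (7). Apart possibly from the null set $\{x\}$, each nonempty block is an annulus $A'$ of outer radius at most $1$ with $\mu(2A')\le\eta_i/2$. By (a) and Lemma 3, $\nu_i(A')\le C\Lambda_i$. This proves (P3) and completes the proof of Proposition 1. $\square$

## 4. Proof of Theorem A

Using barycentric coordinates, identify $M$ with a subcomplex of the standard simplex in $\mathbb R^{K_0}$. In this section, lengths and derivatives on a simplex refer to this Euclidean structure. If $v$ is a vertex of an $n$-simplex $\sigma$ and $Z\subset\sigma$, then (T2) gives
$$\mathcal H^k_g(Z)\le C\,w(v)\,\mathcal H^k_{\rm Eucl}(Z).\tag{8}$$

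Let $\mathcal L$ be the compact set of affine maps $L(z)=Qz-b$ from $\mathbb R^m$ to $\mathbb R^c$, where $Q$ has orthonormal rows and $|b|\le1$. Every affine subspace of codimension $c$ that meets the unit ball equals $L^{-1}(0)$ for some $L\in\mathcal L$. Put
$$q=c(m+1)+1,\qquad\text{so that}\qquad\dim\mathcal L<q\le Cm .$$

### 4.1. Two general position lemmas

Write $\sigma^{(c-1)}$ for the $(c-1)$-skeleton of $\sigma$.

**Lemma 5.** Let $\mathcal P$ be a partition of $K_0$, and let $\Phi:M\to\mathbb R^m$ be affine on simplices. For a dense set of $\Xi\in W(\mathcal P)$ there is $\gamma>0$ with the following property. For each $L\in\mathcal L$ there are at most $(n+1)q$ classes of $\mathcal P$ such that every $n$-simplex $\sigma$ with
$$\min_{\sigma^{(c-1)}}|L\circ(\Phi+\Xi)|<\gamma\tag{9}$$
has a vertex in one of them.

*Proof.* Call a collection of $n$-simplices *independent* if no class of $\mathcal P$ meets two of them. Let $\sigma_1,\dots,\sigma_q$ be independent, and let $y_s\in\sigma_s^{(c-1)}$. The values $\Xi(y_1),\dots,\Xi(y_q)$ can be prescribed arbitrarily. So for fixed $L,y_1,\dots,y_q$, the equations
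$$L\big(\Phi(y_s)+\Xi(y_s)\big)=0\qquad(1\le s\le q)$$
define an affine subspace of $W(\mathcal P)$ of codimension $qc$. The semialgebraic set of all solutions $(\Xi,L,y_1,\dots,y_q)$ therefore has dimension at most
$$\dim W(\mathcal P)-qc+\dim\mathcal L+q(c-1)<\dim W(\mathcal P).$$

Choose $\Xi$ outside the projections of these finitely many sets. By compactness there is $\gamma>0$ such that no $L\in\mathcal L$ satisfies (9) on $q$ independent simplices.

Given $L$, take a maximal independent collection of simplices satisfying (9). It has fewer than $q$ members, and the classes that meet them have the required property. $\square$

Let $\mathcal Q_e$ be the space of restrictions to $M$ of polynomial maps $\mathbb R^{K_0}\to\mathbb R^e$ of degree at most $q$. It contains all maps that are affine on simplices. Put
$$\mathcal R=\{f\in\mathcal Q_c:\dim f^{-1}(0)\le k\},\qquad \mathcal R^*=\{f\in\mathcal Q_c:f-z\in\mathcal R\text{ for all }z\in\mathbb R^c\}.$$

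**Lemma 6.** For a dense set of $\Psi\in\mathcal Q_m$, we have $L\circ\Psi\in\mathcal R$ for every surjective affine map $L:\mathbb R^m\to\mathbb R^c$. Moreover, $\mathcal R^*$ is path connected.

*Proof.* The values of $f\in\mathcal Q_c$ at $q+1$ distinct points can be prescribed arbitrarily. So the set of tuples $(f,y_0,\dots,y_q)$, where the $y_s$ are distinct zeros of $f$, has dimension $\dim\mathcal Q_c+(q+1)k$. Its fibre over any $f\notin\mathcal R$ has dimension at least $(q+1)(k+1)$. Hence the semialgebraic set $\mathcal Q_c\setminus\mathcal R$ has codimension at least $q+1$.

For each surjective $L$, the map $\Psi\mapsto L\circ\Psi$ is an affine surjection $\mathcal Q_m\to\mathcal Q_c$. The maps $L$ form a family of dimension $q-1$. So the exceptional $\Psi$ form a semialgebraic set of positive codimension.

Likewise, $\mathcal Q_c\setminus\mathcal R^*$ has codimension at least $q+1-c\ge2$. So any two points of $\mathcal R^*$ are joined in $\mathcal R^*$ by segments to a generic third point. $\square$

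### 4.2. Construction of $\Psi$

For a piecewise smooth map $\Phi$, let $\|\Phi\|$ be the supremum of $|\Phi|$ and $|d\Phi|$ over all $n$-simplices. Start with $\Psi_{-1}=0$ and $\beta_{-1}=1$.

For $i=0,\dots,I$, apply Lemma 5 to $\mathcal P_i$ and $\Psi_{i-1}$. It gives $\Xi_i\in W(\mathcal P_i)$ with $\|\Xi_i\|\le\beta_{i-1}/4$, and a number $\gamma_i>0$. Put $\Psi_i=\Psi_{i-1}+\Xi_i$. Call an $n$-simplex $\sigma$ *$(i,L)$-good* if
$$|L\circ\Psi_i|\ge\gamma_i\quad\text{on }\sigma^{(c-1)}.$$

An affine map of rank less than $c$ that vanishes somewhere on $\sigma$ also vanishes somewhere on $\sigma^{(c-1)}$: consider an extreme point of its zero set. So on a good simplex, $L\circ\Psi_i$ has no zero or has rank $c$.

For each $\sigma$, the set of $L$ for which $\sigma$ is $(i,L)$-good is compact. We can therefore choose $0<\beta_i\le\beta_{i-1}/2$ such that, for every $L$ and every $(i,L)$-good $\sigma$, one of the following holds:

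1. $|L\circ\Psi_i|\ge\beta_i$ on $\sigma$;
2. the linear part of $L\circ\Psi_i|_\sigma$ has $c$ singular values that are at least $\beta_i$.

This completes step $i$.

Finally, choose $\Psi\in\mathcal Q_m$ as in Lemma 6 with $\|\Psi-\Psi_I\|\le\beta_I/4$. Then
$$\|\Psi-\Psi_i\|\le\beta_i/2\qquad(-1\le i\le I).\tag{10}$$
In particular $|\Psi|\le1/2$. So it suffices to estimate $Z=(L\circ\Psi)^{-1}(0)$ for $L\in\mathcal L$.

### 4.3. The volume estimate

Fix $L\in\mathcal L$.

**Claim.** If $\sigma$ is $(i,L)$-good and meets $Z$, then $\sigma$ has a vertex $v\in S^i$, and $\mathcal H^k_g(Z\cap\sigma)\le Cw(v)$.

By (10), alternative 1 is impossible. So alternative 2 holds, and (P1) provides the vertex $v$.

Let $H$ be the linear part of $L\circ\Psi_i|_\sigma$, and let $\pi$ be the orthogonal projection onto $(\ker H)^\perp$. For $y,y'\in Z\cap\sigma$, (10) gives
$$\beta_i|\pi(y-y')|\le|H(y-y')|\le\tfrac12\beta_i|y-y'| .$$
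So projection onto the $k$-plane $\ker H$ is injective on $Z\cap\sigma$, with a 2-Lipschitz inverse. Thus $\mathcal H^k_{\rm Eucl}(Z\cap\sigma)\le C$, and (8) proves the claim.

Now sort the $n$-simplices that meet $Z$ by the first $i$ for which they are $(i,L)$-good. Recall that each vertex lies in at most $C$ simplices.

*Simplices that are good at $i=0$.* By the claim and (P2), they contribute at most $CV^{k/n}(m+V_0)^{c/n}$.

*Simplices that are first good at some $i\ge1$.* They are not $(i-1,L)$-good. By Lemma 5, each has a vertex in one of at most $(n+1)q$ classes $Y\in\mathcal P_{i-1}$. The vertex given by the claim then lies in $S^i\cap Y^{+\delta}$. By (P3), these simplices contribute at most
$$Cq\,2^{-i}(i+1)^c(V/m)^{k/n}.$$
The sum over $i$ is at most $CV^{k/n}m^{c/n}$.

*Simplices that are never good.* By Lemma 5 at step $I$ and (P4), there are at most $C'\delta^{-1/2}$ of them. On each, $Z$ has dimension at most $k$ and is defined by $c$ polynomials of degree at most $q$ in $n$ variables. Since $q$ does not depend on $\delta$, (T4) and (8) give $\mathcal H^k_g(Z\cap\sigma)\le C'\delta^k$.

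Altogether,
$$\mathcal H^k_g(Z)\le CV^{k/n}(m+V_0)^{c/n}+C'\delta^{k-1/2}.$$
Choose $\delta$ so that the last term is at most $V^{k/n}$. Since $m+V_0\le2(m+\operatorname{MCV})$, Theorem A follows. $\square$

## 5. From zero sets to sweepouts

The triangulation is now fixed, and constants $\Gamma$ may depend on it and on $q$. The Euclidean metric on $M\subset\mathbb R^{K_0}$ is bi-Lipschitz equivalent to $g$, so both define the same flat topology.

Let $\mathcal R_0$ be the set of $f\in\mathcal Q_c$ whose restriction to each closed simplex, of every dimension, has $0$ as a regular value. This set is open and lies in $\mathcal R$. By Sard's theorem, for every $f\in\mathcal Q_c$ we have $f-z\in\mathcal R_0$ for almost every $z$.

For $f\in\mathcal R_0$, the zero set meets each $n$-simplex in a cooriented $k$-manifold with corners. The boundaries cancel across $(n-1)$-faces. This gives a multiplicity one cycle $\mathbf Z(f)$ with coefficients in $G$. By the implicit function theorem it depends continuously on $f\in\mathcal R_0$.

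The next lemma extends the continuity and non-concentration statements of [BBH] to our setting.

**Lemma 7.** The map $\mathbf Z$ extends to a flat-continuous map from $\mathcal R$ to the $k$-cycles of finite mass. It satisfies $\|\mathbf Z(f)\|(B_r)\le\Gamma r^k$ for all $f\in\mathcal R$ and all open balls $B_r$.

*Proof.* On $\mathcal R_0$ the mass bound follows from (T4).

Let $f\in\mathcal R$ and $\varepsilon>0$. If $f$ has no zeros, then $\mathbf Z=0$ near $f$. Otherwise $f^{-1}(0)$ is compact and $\mathcal H^{k+1}$-null. Cover it by finitely many open balls of radii $r_s$ with $\sum r_s^{k+1}<\varepsilon$, and put $\tau=\min r_s$. Choose a convex open neighbourhood $\mathcal U$ of $f$ in $\mathcal Q_c$ whose members have all their zeros in these balls.

For $f',f''\in\mathcal U\cap\mathcal R_0$, define
$$h(y,t)=(1-t/\tau)f'(y)+(t/\tau)f''(y)\qquad\text{on }M\times[0,\tau].$$
For almost every small $z$, the set $h^{-1}(z)$ is a $(k+1)$-chain. Its projection to $M$ has boundary $\pm(\mathbf Z(f''-z)-\mathbf Z(f'-z))$.

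This set is defined by equations of degree at most $q+1$, and it lies in a union of balls of radii $2r_s$. By (T4) its mass is at most $\Gamma\varepsilon$, with $\Gamma$ independent of $\tau$. Letting $z\to0$, we find that $\mathbf Z(f')$ and $\mathbf Z(f'')$ have flat distance at most $\Gamma\varepsilon$.

Thus the oscillation of $\mathbf Z|_{\mathcal R_0}$ tends to zero at each point of $\mathcal R$. The masses are uniformly bounded and $\mathcal R_0$ is dense, so the compactness theorem gives a continuous extension. The mass bound passes to the limit by lower semicontinuity. $\square$

**Lemma 8.** For $f\in\mathcal R^*$, the map $z\mapsto\mathbf Z(f-z)$ on $S^c=\mathbb R^c\cup\{\infty\}$ corresponds to $\pm[M]$ under Almgren's isomorphism.

*Proof.* Let $f_1$ be affine on simplices, with the images of the vertices in general position. It has rank $c$ on every $n$-simplex, so $f_1\in\mathcal R^*$. Join $f$ to $f_1$ by a path $f_t$ in $\mathcal R^*$, using Lemma 6. By Lemma 7, $\mathbf Z(f_t-z)$ is a homotopy. It vanishes for large $|z|$, uniformly in $t$. So it suffices to treat $f_1$.

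Take a fine cubical grid in $\mathbb R^c$, transverse to $f_1$ on every simplex. The preimages of its $j$-cells are polyhedral $(k+j)$-chains. With the usual signs they form a chain map extending $z\mapsto\mathbf Z(f_1-z)$ on the grid vertices. For $j\ge1$ their masses tend to zero uniformly with the mesh.

Almgren's class is, by definition, the sum of the chains assigned to the $c$-cells. That sum is $\pm[M]$. $\square$

### Proof of Theorem B

Take $m=c(p+1)$, and let $\Psi$ be the map constructed in Section 4. Let $\mathrm{Gr}$ be the Grassmannian of $c$-planes in $\mathbb R^m$, taken to be oriented planes if $G=\mathbb Z$. It is connected. Let
$$E=\{(P,z):P\in\mathrm{Gr},\ z\in P\}$$
be the tautological bundle, and let $X=E\cup\{\infty\}$ be its Thom space, which is a finite complex. Define
$$F(P,z)=\mathbf Z\big(Q(\Psi-z)\big),\qquad F(\infty)=0,$$
where the rows of $Q$ form an orthonormal basis of $P$, positively oriented if $G=\mathbb Z$.

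By the choice of $\Psi$, the argument of $\mathbf Z$ lies in $\mathcal R$. Composing a map with an element of $SO(c)$, or of $O(c)$ if $G=\mathbb Z_2$, does not change $\mathbf Z$. This is clear on $\mathcal R_0$ and follows on $\mathcal R$ by continuity. So $F$ is well defined.

The map $F$ vanishes for $|z|>1$. By Lemma 7 it is continuous on $X$ and has no concentration of mass.

Each $F(P,z)$ is a flat limit of cycles $\mathbf Z(Q(\Psi-z_s))$ with $Q(\Psi-z_s)\in\mathcal R_0$. The mass of such a cycle is $\mathcal H^k_g(\Psi^{-1}(z_s+P^\perp))$. Theorem A and lower semicontinuity give
$$\sup_X\mathbf M(F)\le C\,V^{k/n}(p+\operatorname{MCV})^{c/n}.$$

It remains to compute $F^*\lambda^p$. The group $H^c(X;G)\cong G$ is generated by the Thom class $u$, and restriction to a fibre sphere $P\cup\{\infty\}$ is an isomorphism on this group. Since $Q\Psi\in\mathcal R^*$, Lemma 8 gives $F^*\lambda=\pm u$.

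Under the Thom isomorphism, $u^p$ corresponds to $e^{p-1}$. Here $e$ is the Euler class of $E$, which is $w_c$ if $G=\mathbb Z_2$. The classifying map from $\mathrm{Gr}$ to $BO(c)$ or $BSO(c)$ is an isomorphism on cohomology in degrees below $m-c=cp$, and $e^{p-1}$ has degree $c(p-1)$.

All powers of $w_c$ are nonzero in $H^*(BO(c);\mathbb Z_2)$, and also in $H^*(BSO(c);\mathbb Z_2)$ when $c\ge2$. For even $c$, all powers of $e$ are nonzero in $H^*(BSO(c);\mathbb Q)$ [MS]. Hence $F^*\lambda^p\ne0$ in all the stated senses. $\square$

### Proof of Corollary C

For part 1, rescaling $g$ gives $\operatorname{MCV}\le\kappa^nV$. Apply Theorem A with $m=c$.

For part 2, place $\Omega$ in a large flat torus $M$. Choose a conformal factor equal to $1$ on $\Omega$, with total volume at most $2\operatorname{Vol}(\Omega)$. Then $\operatorname{MCV}=0$. Take the family from Theorem B modulo chains supported in $M\setminus\Omega$. This gives a continuous family of relative flat cycles in $\Omega$, of no greater mass.

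Almgren's isomorphism is natural, and $H_n(M)\to H_n(M,M\setminus\Omega)$ is an isomorphism. So the fundamental class again pulls back to $\pm u$, and the family is a $p$-sweepout. $\square$
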